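\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\om{\omega}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\vt{\vartheta}

\begin{document}

\title[Flags of foliations]{Existence of flags of foliations\\ with a member of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nested families of foliations on closed manifolds, the largest member having codimension one. We prove that a flag of oriented distributions is homotopic to such a family if and only if its normal bundles are those of a Haefliger flag. For a single foliation this is Thurston's theorem of 1976. The singularities of the smaller members are pushed into tubes around closed transversals, and are then removed by spiraling along spheres which approximate cubical hypersurfaces.
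\end{abstract}

\maketitle

\section{Introduction}

We extend Thurston's existence theorem in codimension one to nested families of foliations. Everything is of class $C^\infty$.

\begin{thm}\label{main}
Let $M$ be a closed oriented manifold and let
$$TM=E_0\supset E_1\supset\dots\supset E_k\neq 0$$
be a flag of oriented subbundles, $E_1$ having corank one. This flag is homotopic to the tangent flag of nested foliations $\F_1\supset\dots\supset\F_k$ if and only if $M$ carries a Haefliger flag whose normal bundles are isomorphic to $E_0/E_1,\dots,E_{k-1}/E_k$.
\end{thm}

Here are the definitions. Fix a splitting $\R^d=\R^{d_1}\times\dots\times\R^{d_k}$ into blocks. A local diffeomorphism of $\R^d$ is \emph{triangular} if its $j$-th component depends only on the first $j$ blocks and the diagonal blocks of its Jacobian matrix have positive determinants. Let $\Gamma$ be the groupoid of germs of such maps. A \emph{Haefliger flag} $\xi$ on a manifold $V$ is a $\Gamma$-structure \cite{haef}. It is given by maps $F:U\to\R^d$ on open sets, called \emph{charts} and subject to no rank condition, which are related by a cocycle of germs in $\Gamma$. It determines:
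\begin{itemize}
\item a vector bundle $\nu$ of rank $d$, glued by the Jacobian matrices, and the \emph{normal bundles} $\nu_1,\dots,\nu_k$, glued by their diagonal blocks;
\item a morphism $d\xi:TV\to\nu$, equal to $dF$ in each chart.
\end{itemize}
The subscript $\le j$ means that only the first $j$ blocks are kept, and $\xi_1$ stands for $\xi_{\le1}$. A flag of co-oriented foliations is the same thing as a Haefliger flag for which $d\xi$ is onto. Hence the condition in theorem \ref{main} is necessary.

The product of $k$ co-oriented Haefliger structures is a Haefliger flag, and so is the restriction of a flag of foliations to a submanifold. This gives the following consequences.

\begin{cor}
A flag as in theorem \ref{main} is homotopic to an integrable one in each of the following cases:
\begin{enumerate}
\item its preimage in $T(M\times\R)$ is homotopic to an integrable flag;
\item each $E_{j-1}/E_j$ is the normal bundle of some Haefliger structure, for instance a trivial bundle.
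\end{enumerate}
In particular, a closed parallelizable $n$-manifold carries nested foliations of all the dimensions $1,\dots,n-1$.
\end{cor}

For $k=1$, theorem \ref{main} is due to J.~Wood in dimension 3 \cite{wood} and to W.~Thurston in general \cite{th76}. G.~Meigniez gave another proof, which in dimension at least 4 produces a \emph{minimal} foliation, that is, one with dense leaves \cite{meig}. Flags of foliations have mainly been studied through their characteristic classes, starting with B.~Feigin \cite{feigin}; see also \cite{cm,khor}. On open manifolds their existence is governed by Haefliger's theorem \cite{haef}. We know of no published counterpart on closed manifolds.

One cannot just apply the theorems of \cite{th74,th76} to one member after the other. The first member must be chosen so that a Haefliger flag still lies over it. The second one must then be built on all the leaves of the first at once. The leafwise $h$-principle of M.~Bertelson \cite{bert} needs a function without leafwise local maxima, so it does not apply on a closed manifold.

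To describe the construction we use the following terms. A \emph{formal flag} is a pair $(\xi,\om)$, where $\om:TV\to\nu$ is an epimorphism. Its \emph{kernels} are the subbundles $\ker\om_{\le j}$. It is \emph{$j$-holonomic} where $\om_{\le j}=d\xi_{\le j}$, and \emph{holonomic} where this holds for $j=k$. A \emph{deformation} is a compactly supported change of $(\xi,\om)$ which changes the flag of kernels by a compactly supported homotopy. For instance, a chart $F$ may be altered at will on a compact subset of its domain, the $\R^d$-valued form $\om$ being kept. Also, any homotopy of the epimorphism $\om_{\le j}$ lifts to a homotopy of $\om$; this will be used without mention.

The plan is as follows. In section \ref{first} we check that Meigniez's construction can be carried out under a Haefliger flag. This reduces theorem \ref{main} to the next statement.

\begin{thm}\label{sub}
Let $M$ be a closed oriented manifold of dimension $n\ge4$. Let $(\xi,\om)$ be a $1$-holonomic formal flag on $M$, with $d_1=1$ and $d<n$, such that the foliation $\F$ defined by $\xi_1$ is minimal. Then the flag of kernels is homotopic to the tangent flag of a flag of foliations whose first member agrees with $\F$ outside finitely many disjoint tubes around closed transversals.
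\end{thm}

In section \ref{wrinkles} the singularities of one member are given a fixed shape, by means of the wrinkling theorem of Y.~Eliashberg and N.~Mishachev \cite{em}; they used it for a single foliation of higher codimension in \cite{em3}. In section \ref{tubes} each wrinkle is prolonged along a closed transversal, as Thurston does with his holes \cite{th76}. The result is a tube in which the data are the same on every leaf. In section \ref{filling} these tubes are filled. We pleat the leaves in the manner of V.~Po\'enaru \cite{po} and replace each fold by a compact leaf. The point which makes this possible is lemma \ref{cubical}: any closed two-sided hypersurface immersed in $\R^p$ can be moved so as to become transverse to a flow which acts on each coordinate separately.

We do not treat flags without a member of codimension one, and we make no claim about the concordance class of the Haefliger flag that is produced.

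\section{Regularization of the first member}\label{first}

In this section $d_1=1$, and the first coordinate of $\R^d$ is denoted by $t$.

\begin{lemma}\label{arc}
Let $\xi$ be a Haefliger flag and $\gamma$ an embedded compact arc.

{\rm 1)} There is a chart of $\xi$ defined near $\gamma$.

{\rm 2)} Assume that near $\gamma$ the structure $\xi_1$ is a foliation transverse to $\gamma$, defined by a submersion $t$. Then two germs of charts at the ends of $\gamma$, with first component $t$, extend to a chart along $\gamma$ with first component $t$.
\end{lemma}

\begin{proof}
Every germ in $\Gamma$ extends to a triangular diffeomorphism of $\R^d$. Indeed, up to triangular affine maps it is tangent to the identity at $0$, and one multiplies the nonlinear part of its $j$-th component by a cut-off function of the first $j$ blocks, rescaled to have small support. So the charts met along $\gamma$ can be matched one after the other, which proves 1).

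In 2), start with a chart $F$ along $\gamma$ and arrange that its first component is $t$. Near each end, the given chart is $F$ followed by a map $(t,w)\mapsto(t,\kappa_t(w))$, where the $\kappa_t$ are triangular diffeomorphisms of $\R^{d-1}$. These form a smoothly path-connected group, as one sees by conjugating with homotheties. Since $t$ is injective on $\gamma$, it suffices to join the two germs of paths $t\mapsto\kappa_t$.
\end{proof}

We need Theorem A of \cite{meig}, together with the supports of the moves by which it is proved there (see the account in the introduction of that paper, and its section 2). A \emph{flow box} is a domain $D^{n-1}\times[-1,1]$ near which a structure is the foliation by horizontal disks.

\begin{thm}[Meigniez]\label{meigniez}
Let $M$ be closed and connected, of dimension $n\ge4$. Let $\xi_1$ be a co-oriented Haefliger structure of codimension one with Morse singularities, and let $E_1$ be a co-oriented hyperplane field. A minimal foliation, with tangent field homotopic to $E_1$, is obtained from $\xi_1$ in three stages.
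\begin{itemize}
\item[(a)] One makes finitely many successive modifications, each supported in a flow box or in an arbitrarily small neighborhood of a singular point. They remove the centers, make the leaves dense and create pairs of singularities.
\item[(b)] The singularities are then joined in pairs by disjoint arcs. Each pair is cancelled inside an arbitrarily small neighborhood of its arc, a compact domain of this neighborhood, called a hole, being left unfoliated.
\item[(c)] Disjoint flow boxes, called galleries, are attached by their two ends to the holes. The foliation is erased in the galleries, and then extended over the union of the holes and the galleries.
\end{itemize}
\end{thm}

\begin{prop}\label{top}
Let $M$ and $E_1$ be as in theorem \ref{meigniez}, and let $\xi$ be a Haefliger flag on $M$. There is a Haefliger flag $\xi'$, with normal bundles isomorphic to those of $\xi$, such that $\xi'_1$ is a minimal foliation whose tangent field is homotopic to $E_1$.
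\end{prop}

\begin{proof}
By Haefliger's graph construction \cite{haef}, $\xi$ is induced by a map from $M$ to a manifold carrying a flag of foliations. After a generic perturbation of this map, $\xi_1$ has Morse singularities.

A \emph{splitting} of $\xi$ over an open set $R$ is an atlas of $\xi|R$ made of charts $(t_\alpha,v)$, with one and the same map $v:R\to\R^{d-1}$, whose transition germs act on the first coordinate only. If $\xi_1$ is modified on a compact subset of $R$, the product of the new structure with $v$ agrees with $\xi$ outside this subset. So the modification lifts to $\xi$, and $\nu_2,\dots,\nu_k$ are unchanged. It remains to find a splitting near the support of each move in theorem \ref{meigniez}.

A chart provides a splitting. By lemma \ref{arc}, this takes care of the moves supported near a point or near an arc. A flow box can be pushed into the domain of a chart along its axis by an isotopy which preserves each leaf and is supported in a slightly larger box. We replace $\xi$ with its pullback under the end of this isotopy. Then $\xi_1$ is unchanged, and $\xi$ is split near the box.

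After stage (b), the Haefliger flag is defined off the holes. It is split around each hole, by a map $v$ which is defined on the hole too. By lemma \ref{arc}, 2), these splittings extend along the axes of the galleries. An isotopy along the leaves, fixed near the holes, pushes each gallery into any given neighborhood of the union of its axis and its two ends. Pulling back once more, we get a splitting near the union of the holes and the galleries. So stage (c) lifts as well.
\end{proof}

\begin{cor}
Theorem \ref{sub} implies theorem \ref{main}.
\end{cor}

\begin{proof}
We may assume $M$ connected. For $n\le3$, theorem \ref{main} follows from \cite{wood} and the integrability of line fields. For $n\ge4$, apply proposition \ref{top} and let $\F$ be the minimal foliation. Carry the whole flag along the homotopy, so that $E_1=T\F$. Filtered vector bundles split, so the isomorphisms $E_{j-1}/E_j\cong\nu_j$ come from an epimorphism $\om$ with kernels $E_j$, and we may take $\om_{\le1}=d\xi'_1$. Now apply theorem \ref{sub}.
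\end{proof}

\section{Round wrinkles}\label{wrinkles}

Here the blocks are arbitrary and $d\le\dim V$. We fix an index $j$ and denote a point of $\R^{d_1}\times\dots\times\R^{d_j}$ by $(b,u)$, where $u\in\R$ is the last coordinate.

Consider an open set of $V$ with coordinates $(b,z,x)$, where $z\in\R$. A covector is \emph{admissible} if its restriction to the slice $b=const$ is not of the form $-c\,dz$ with $c\ge0$. We call the open set \emph{adapted} if it carries a chart $F$ in which
$$F_{\le j}=\bigl(b,u(b,z,x)\bigr),\qquad \om_{\le j}=(db,\vt),$$
the $1$-form $\vt$ being admissible everywhere and equal to $du$ outside a compact subset. The compact set where $du$ is not admissible is the \emph{membrane}.

\begin{rem}\label{star}{\rm
The admissible covectors form an open set which is star-shaped about $dz$, hence contractible. So, if $u$ is changed on a compact subset of an adapted set, $\vt$ can be deformed through admissible forms until it equals the new $du$ outside any given neighborhood of the new membrane. In particular, the zone where $\vt\ne du$ may always be shrunk towards the membrane.}
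\end{rem}

\begin{defn}
A \emph{wrinkle} is an adapted set in which
$$u=z^3-3\la(b)z+Q(x),$$
where $Q$ is a nondegenerate quadratic form and the membrane $\{x=0,\ z^2\le\la(b)\}$ is a smooth compact disk. The wrinkle is \emph{round} if $\la(b)=1-|b|^2$.
\end{defn}

\begin{prop}\label{round}
Let $(\xi,\om)$ be $(j-1)$-holonomic on $V$ and $j$-holonomic near a closed set $A$. Let $K\subset V$ be compact. There is a deformation, supported near $K$ and away from $A$, and not affecting the first $j-1$ blocks, after which the formal flag is $j$-holonomic near $K$ except in finitely many disjoint round wrinkles. These avoid $A$ and can be taken arbitrarily small.
\end{prop}

\begin{proof}
We use the fibered wrinkling theorem \cite[Theorem 1.5B]{em}. Its data are a submersion $\pi:U\to P$, a map $g:U\to\R^l$, and an epimorphism $\phi:\ker d\pi\to\R^l$ equal to $dg$ near a closed set. It gives a homotopy of $(g,\phi)$, fixed near this set and $C^0$-small on $g$, after which $\phi=dg$ except near some disjoint, arbitrarily small disks. Near each disk, in suitable fibered coordinates on $U$ and on $P\times\R^l$, the map $(\pi,g)$ reads
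$$(b,z,x)\mapsto\bigl(b,\ z^3-3(1-|b|^2)z+Q(x)\bigr),$$
and $\phi$ is obtained from its differential by replacing the $z$-derivative of the last component with a function positive on $\{x=0\}$.

Let $\xi$ be induced by a map $s$ into a manifold with a flag of foliations. Write $K$ as a finite union of compact sets $K_i$, each of which is sent by $s$ into a foliated chart. This property survives $C^0$-small changes of $s$. Near $K_i$, apply the theorem with $\pi=F_{\le j-1}$ and $g=F_j$. We do it in the complement of small neighborhoods of the membranes already built, relative to collars of these neighborhoods and to $A\cup K_1\cup\dots\cup K_{i-1}$. The homotopy is cut off outside a neighborhood of $K_i$ and of the new disks which meet $K_i$.

The change of coordinates on $P$ in the normal form need not be triangular, so we undo it. If necessary we also change the signs of $u$, $z$ and $Q$, to respect the orientation of the $j$-th block. In this way we get finitely many wrinkles, which may fail to be round. They are cut into round ones by the next lemma, a variant of the chopping of \cite{em}.

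\begin{lemma}\label{chop}
Let $h(b,z)$ be a function on an open set $\Omega$, such that $\Delta=\{\partial_zh\le0\}$ is compact. There are functions $h'$, arbitrarily $C^0$-close to $h$ and equal to $h$ outside a compact subset of $\Omega$, such that $\partial_zh'>0$ outside finitely many disjoint disks $\{|\beta|^2+\zeta^2\le1\}$, near each of which
\begin{equation}\label{cubic}
h'=c_l(b)+\alpha\bigl(\zeta^3-3(1-|\beta|^2)\zeta\bigr),\qquad
\beta=\frac{b-b_l}{\delta},\quad \zeta=\frac{z-z_l}{\sigma}.
\end{equation}
Here $\alpha,\delta,\sigma$ are positive constants and $c_l$ is smooth.
\end{lemma}

\begin{proof}
Put $\mu_0(\beta)=(1-|\beta|^2)^{3/2}$. Choose a smooth function $\mu$, with compact support in the open unit ball, such that $0\le\mu\le\mu_0$, and $\mu\ge\frac12$ for $|\beta|\le\frac12$. Choose an odd function $S$, supported in $[-1,1]$ and smooth except for a jump from $1$ to $-1$ at $0$, such that $S'\ge0$ everywhere else and $S'\ge1$ on $[-\frac12,\frac12]\smallsetminus\{0\}$.

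For small $\delta$, cover $\Delta$ by cylinders $\{|b-b_l|<\delta/2,\ |z-z_l|<\delta/2\}$ with distinct $z_l$. We require that the cylinders four times larger be relatively compact in $\Omega$ and have multiplicity bounded independently of $\delta$. Fix $C>\max_\Delta|\partial_zh|$, put $\alpha=C\delta$, and define
$$h^*=h+2\alpha\sum_l\mu\Bigl(\frac{b-b_l}{\delta}\Bigr)S\Bigl(\frac{z-z_l}{\delta}\Bigr).$$
Then $h^*-h=O(\delta)$, and $\partial_zh^*>0$ away from the jumps. The one-sided limits of $h^*$ at $z=z_l$ are $c_l(b)\pm2\alpha\mu(\beta)$, with $c_l$ smooth.

Take $\sigma<\delta/2$ so small that the intervals $[z_l-2\sigma,z_l+2\sigma]$ are disjoint. For $|\beta|\le1$ we have
$$h^*(b,z_l-2\sigma)<c_l+2\alpha\mu_0,\qquad c_l-2\alpha\mu_0<h^*(b,z_l+2\sigma).$$
Now $c_l+2\alpha\mu_0$ and $c_l-2\alpha\mu_0$ are the values of (\ref{cubic}) at the points where the $z$-line enters and leaves the disk. So, locally in $b$, the germ (\ref{cubic}) along the disk can be joined to the germs of $h^*$ at $z_l\pm2\sigma$ with positive $z$-derivative. For $|\beta|>1$ we use $h^*$ itself. These conditions are convex, and a partition of unity in $b$ yields $h'$. It differs from $h$ by $O(\delta)$.
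\end{proof}

We return to the proof of proposition \ref{round}. A wrinkle contains a neighborhood $\Omega\times\{|x|\le\ep\}$ of its membrane. Apply the lemma to $h=z^3-3\la(b)z$, and replace $u$ with
$$u'=h+\chi(x)(h'-h)+Q(x),$$
where $\chi$ is supported in $\{|x|<\ep\}$ and equals $1$ near $0$. If $h'$ is close enough to $h$, then $d_xu'\neq0$ for $x\ne0$. So the new membrane is the union of the disks of the lemma, and remark \ref{star} applies. Near one of these disks, the change $(b,u)\mapsto(\beta,(u-c_l(b))/\alpha)$ is triangular. Together with the coordinates $(\beta,\zeta,x/\sqrt\alpha)$, it turns $u'$ into a round wrinkle.
\end{proof}

\section{From wrinkles to tubes}\label{tubes}

From now on we are in the setting of theorem \ref{sub}. We put $p=n-1$ and $S^1=\R/4\Z$.

\begin{defn}\label{tube}
A \emph{standard tube} is a domain $S^1\times B\subset M$, where $B$ is a compact $p$-ball, on which $\xi$ and $\om$ are given by the first $d$ components of $(t,f)$ and of $(dt,\phi)$. Here $f:B\to\R^p$ is a map, $\phi:TB\to\R^p$ is a framing, both independent of $t$, and $\phi=df$ near $\partial B$.
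\end{defn}

\begin{prop}\label{closing}
After a deformation which does not change $\F$, there are finitely many disjoint standard tubes such that $(\xi,\om)$ is holonomic near the closure of their complement.
\end{prop}

\begin{proof}
We argue by induction on $j\ge2$. Suppose that some disjoint standard tubes have been built, that the formal flag is holonomic near their boundaries, and that it is $(j-1)$-holonomic outside them. By proposition \ref{round}, we make it $j$-holonomic outside the tubes, except in finitely many round wrinkles. We shall replace these wrinkles, one at a time, with new standard tubes.

Write $b=(t,y)$, so that $(y,z,x)\in\R^p$ are coordinates on the leaves of $\F$. Let $e$ be the number of the variables $x$, and put $c=d_{j+1}+\dots+d_k$. Since $d<n$, we have $c<e$. For a real number $\la$, set
$$W_\la(y,z,x)=\bigl(y,\ z^3+3(|y|^2-\la)z+Q(x)\bigr),\qquad D_\la=\{x=0,\ |y|^2+z^2\le\la\}.$$
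In the wrinkle under consideration $F_{\le j}=(t,W_{1-t^2})$, and the slices of the membrane $\Delta$ are the disks $D_{1-t^2}$.

\subsection*{First step: closing up the coordinates.}
Let $H$ be the Hessian matrix of $Q$. For $\la<0$, the map
$$\Theta_\la(y,z,x)=\bigl(W_\la(y,z,x),\ e^{-zH}x\bigr)=(y,u,x')$$
is an orientation-preserving diffeomorphism of $\R^p$. Indeed, when $y$ and $x'$ are fixed,
$$\frac{\partial u}{\partial z}=3(z^2+|y|^2-\la)+|Hx|^2>3z^2.$$
This also gives $|u-Q(x')|\ge|z|^3$. Therefore, if $N$ is a small closed ball about $0$, the sets $\Theta_\la^{-1}(N)$, $-1\le\la<0$, are uniformly small. We fix $N$ so that these sets, placed in the leaves with $t$ close to $\pm1$, lie in the wrinkle. We then fix a closed ball $K$ about $0$ which is interior to all of them, and a cut-off function $\chi$, supported in the interior of $K$ and equal to $1$ near $0$.

Let $\ep>0$ be small. Consider the two balls $P_\pm$ defined by $t=\pm(1+\ep)$ and $\Theta_{1-t^2}\in N$, and the compact set
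$$C=\Delta\cup\bigl(\{1-\ep\le|t|\le1+\ep\}\times K\bigr)\cup P_+\cup P_-.$$
Remove from $M$ the set $C$, the other membranes and the tubes. Each leaf of $\F$ loses a locally finite family of disjoint disks or points, so it remains connected. Hence the foliation induced on the remaining open set is minimal. The ends of the positive transverse arcs issued from one of its points form a nonempty saturated open subset, which must be everything. So there is an embedded positive transverse arc $\gamma$ from the center of $P_+$ to the center of $P_-$, which follows the $t$-axis near its ends and otherwise avoids what has been removed. By remark \ref{star}, we may assume that the formal flag is $j$-holonomic near $P_+\cup\gamma\cup P_-$.

Extend $t$ to a first integral along $\gamma$, running from $1+\ep$ to $3-\ep$; near $P_-$ it is the old coordinate plus $4$. By lemma \ref{arc}, the chart $F$ extends along $\gamma$. After a translation depending on $t$, we have $F_{\le j}=(t,0)$ on $\gamma$. Near $P_\pm$, the submersion $F_{\le j}=(t,y,u)$ is completed by $x'$ to a system of coordinates. These two systems induce the same orientation on $M$, so $x'$ extends along $\gamma$ with the same property, and vanishes on $\gamma$.

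Rescale $(y,u,x')$ by a positive function of $t$, equal to $1$ near the ends; on the chart this is a triangular change. We get a domain $[1+\ep,3-\ep]\times N$, lying in a thin neighborhood of $P_+\cup\gamma\cup P_-$ and attached to $C$ along $P_\pm$. Extend the function $1-t^2$, from a neighborhood of $[-1-\ep,1+\ep]$, to a function $\la(t)$ on $S^1$ with $-3\ep\le\la<0$ on $(1,3)$. In the new domain, take $(t,\Theta_{\la(t)}^{-1})$ as coordinates.

We have embedded in $M$ a neighborhood $\Omega$ of $\Delta\cup([1-\ep,3+\ep]\times K)$ in $S^1\times\R^p$, on which
$$F_{\le j}=(t,W_{\la(t)}),\qquad \om=(dt,dy,\vt,\psi).$$
After shrinking the zone where $\vt\ne du$, this is an adapted set, except that $t$ is now circle-valued.

One choice has to be made with care. Restricted to the $(z,x)$-directions along $S^1\times\{0\}$, the pair $(\vt,\psi)$ is a loop in the space $\mathcal E$ of epimorphisms $\R^{1+e}\to\R^{1+c}$ with admissible first component. This space has the homotopy type of $SO(e)/SO(e-c)$. As $c<e$, it is connected and $\pi_1SO(e)\to\pi_1\mathcal E$ is onto. We are free to twist $x'$ along $\gamma$ by a loop in $SO(e)$, and we do it so that the loop in $\mathcal E$ is contractible.

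\subsection*{Second step: prolonging the wrinkle.}
Choose a positive function $\la'$ on $S^1$ which equals $\la$ near $[-1+\ep,1-\ep]$ and is at most $3\ep$ outside this interval. Replace $u$ with
$$u'=u-3\bigl(\la'(t)-\la(t)\bigr)\,\chi\, z.$$
The differential of the last component of $W_0$ is admissible away from the origin, and $\chi$ was fixed before $\ep$. So, if $\ep$ is small enough, $du'$ is admissible at the points of $[1-\ep,3+\ep]\times K$ near which $\chi$ is not identically $1$. Hence the slices of the new membrane are the disks $D_{\la'(t)}$, $t\in S^1$, and near them $F_{\le j}=(t,W_{\la'(t)})$. We adjust $\vt$ by remark \ref{star}.

Put $r=\sqrt{\la'(t)}$. The substitution $(y,z,x)\mapsto(ry,rz,r^{3/2}x)$ in the source, and the triangular change $(t,y,u)\mapsto(t,y/r,u/r^3)$ in the target, turn $W_{\la'(t)}$ into $W_1$ and preserve admissibility. We obtain a domain $S^1\times B'$, where $B'$ is a ball neighborhood of $D_1$, near which $F_{\le j}=(t,W_1)$.

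By remark \ref{star} again, we make $\vt$ independent of $t$ and equal to $du$ outside a smaller ball $B''$. Since the loop in $\mathcal E$ is contractible, $\psi$ can then be made independent of $t$ on $S^1\times B'$. We also arrange that $\vt$ and $\psi$ have no $dt$ term there, which does not affect the kernels. Finally we make the last $c$ components of $F$ independent of $t$ on $S^1\times B'$.

\subsection*{Third step: choosing the boundary.}
Complete $(dy,\vt,\psi)$ to a framing $\phi$ of $B'$, and the last $d-1$ components of $F$ to a map $f:B'\to\R^p$. The pair $(f,\phi)$ is a formal flag on $B'$ with blocks of sizes $d_2,\dots,d_k,n-d$. On the shell $B'\smallsetminus B''$, it is holonomic as far as the blocks $d_2,\dots,d_j$ are concerned.

Apply proposition \ref{round} to the next block, on a compact neighborhood of the middle sphere of the shell. The membranes are small disjoint disks, so the sphere can be isotoped off them. On a thin shell about the new sphere, one more block is holonomic. Repeat this for all the remaining blocks. We end with a sphere near which $\phi=df$, and which bounds a ball $B\supset B''$.

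These deformations are supported in the interior of $B'\smallsetminus B''$ and do not affect the blocks $d_2,\dots,d_j$. We perform them on each slice $\{t\}\times B'$. Then $S^1\times B$ is a standard tube, the formal flag is holonomic near its boundary, and the wrinkle has disappeared. When all the wrinkles have been treated, the formal flag is $j$-holonomic outside the tubes. The case $j=k$ is the proposition.
\end{proof}

\section{Filling the tubes}\label{filling}

A flag of foliations is \emph{complete} if it has a member in each codimension. Given proposition \ref{closing}, theorem \ref{sub} follows from the next statement by forgetting the superfluous members.

\begin{prop}\label{fill}
Let $B$, $f$ and $\phi$ be as in definition \ref{tube}. There is a complete flag of foliations on $S^1\times B$ which is defined by $(t,f)$ near the boundary, and whose tangent flag is homotopic, relative to the boundary, to the flag of kernels of $(dt,\phi)$.
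\end{prop}

We begin with the lemma announced in the introduction. On $\R^p$, with coordinates $w_1,\dots,w_p$, consider the vector fields
$$X_m=-\sum_{i=1}^p\sin(2\pi mw_i)\,\partial_i,\qquad m=1,2,\dots$$
Their flows are complete and act on each coordinate separately, so they are triangular for any choice of blocks.

\begin{lemma}\label{cubical}
Let $f:\Sigma\times\R\to\R^p$ be an immersion, where $\Sigma$ is a closed manifold of dimension $p-1$. For $m$ large, $\Sigma\times\{0\}$ is isotopic to a hypersurface transverse to $f^*X_m$.
\end{lemma}

\begin{proof}
Let $h$ be the projection to $\R$. We work on the collar $\{|h|\le1\}$ and use $w=f$ as local coordinates. Choose a smooth even function $\varphi$, positive exactly on $(-1,1)$ and decreasing on $[0,1]$, such that $\varphi(s)+\varphi(s-1)=1$ on $[0,1]$, and $\varphi(s)=e^{-1/(1-|s|)}$ for $|s|<1$ close to $1$. A \emph{vertex} is a point $v$ with $f(v)\in\frac1m\Z^p$. For $m$ large, each vertex near the collar has a bump function
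$$\Psi_v=\prod_i\varphi\bigl(m(w_i-w_i(v))\bigr),$$
supported in a small cube about $v$. These functions form a partition of unity on the collar. Set
$$G=\sum_{h(v)>0}\Psi_v .$$
Then $G=0$ near $h=-1$, and $G=1$ near $h=1$.

The function $\ell(s)=-\sin(2\pi s)\varphi'(s)/\varphi(s)$ is bounded above on $(-1,1)$ and tends to $-\infty$ at $\pm1$. Where $\Psi_v>0$, we have
$$X_m\cdot\Psi_v=m\Psi_v\sum_i\ell\bigl(m(w_i-w_i(v))\bigr).$$
If $0<\Psi_v\le\eta$, one of the factors of $\Psi_v$ is at most $\eta^{1/p}$. So the sum is negative, provided $\eta\in(0,1)$ is small enough. Where $\Psi_v=0$ its differential vanishes. It follows that $X_m\cdot G<0$ along the compact level $\{G=\eta\}$. Hence
$$Y=\{G+\ep h=\eta\}$$
is a hypersurface transverse to $X_m$, for small $\ep>0$.

To find its isotopy class, choose $a>0$ such that $\max_i|\partial_ih|>a$ on the collar. Let $\theta$ be a smooth odd function, zero on $[-a,a]$ and positive on $(a,\infty)$, and put $T=\sum_i\theta(\partial_ih)\,\partial_i$. Then $T\cdot h>0$. If $\partial_ih>a$ at some point and $m$ is large, $h$ increases with $w_i$ on the cubes of the grid containing this point. On such a cube, $G$ is the multilinear interpolation of its values at the vertices, up to an increasing change of each variable. So $\partial_iG\ge0$ at this point. Similarly, $\partial_iG\le0$ where $\partial_ih<-a$. Thus $T\cdot G\ge0$, and $T\cdot(G+\ep h)>0$. Every orbit of $T$ crosses the collar, and meets each of $Y$ and $\Sigma\times\{0\}$ once, transversely. Sliding along the orbits gives the isotopy.
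\end{proof}

In the part of $B$ where $\phi=df$, choose an open collar with coordinates $(v,r)\in S^{p-1}\times(-1,4)$, with $r$ increasing inwards. Let $B_a$ be the ball bounded by $\{r=a\}$. By a \emph{pair} we now mean any framing $\phi$ of $B$, together with an immersion $f$ defined near $\{0\le r\le3\}$ and satisfying $df=\phi$ there. A pair is \emph{fillable at $a$} if the conclusion of proposition \ref{fill} holds on $S^1\times B_a$. The next lemma says that a filling of the larger ball can be fitted into the smaller one.

\begin{lemma}\label{return}
A pair which is fillable at $1$ is fillable at $2$.
\end{lemma}

\begin{proof}
Put $r_1=5/2$ and $r_2=1/2$. Apply lemma \ref{cubical} in the shells $2<r<3$ and $0<r<1$. After changing the coordinates $(v,r)$ on compact subsets of these shells, we have
\begin{equation}\label{flow}
f(v,r)=\Phi_i^{\,r-r_i}\bigl(f(v,r_i)\bigr)\qquad\text{for $r$ near $r_i$,}
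\end{equation}
where $\Phi_i$ is the flow of some $\pm X_m$.

Choose $\rho:[2,3]\to[0,3]$, equal to the identity near both ends, which increases from $2$ to $r_1$, then decreases to $r_2$, then increases to $3$. Its only critical points are the two turning points $\sigma_1<\sigma_2$. Let $\sigma_3>\sigma_2$ be the point where $\rho=1$. On the annulus $S^1\times[2,3]$, take a vector field
$$Z=\alpha(r)\,\partial_r+\beta(r)\,\partial_t$$
such that $\alpha$ has the sign of $\rho'$, $\beta\ge0$, and $\beta(\sigma_1),\beta(\sigma_2)>0$. We require $Z=\partial_r/\rho'$ outside very small neighborhoods of $\sigma_1$ and $\sigma_2$. This field has no zeros.

We define a flag of foliations on $S^1\times B_2$ by three kinds of charts.
\begin{itemize}
\item For $r\le\sigma_3$, away from the turning points, we use $\bigl(\pm t,f(v,\rho(r))\bigr)$, with the sign of $\rho'$.
\item Near $r=\sigma_i$, $i=1,2$, we take positively oriented local coordinates $(\tau,s)$ on the annulus in which $Z=\partial_s$, and we use $\bigl(\tau,\Phi_i^s(f(v,r_i))\bigr)$.
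\item The map $\rho$, extended by the identity on $B_3$, identifies $B_{\sigma_3}$ with $B_1$. On $S^1\times B_{\sigma_3}$ we use the given filling.
\end{itemize}
The charts of the second kind are local diffeomorphisms, because $\Phi_i$ is transverse to the immersed sphere $f(\cdot,r_i)$. Two of them differ locally by a map
$$(\tau,w)\mapsto\bigl(\tau'(\tau),\ \Phi_i^{\kappa(\tau)}(w)\bigr),$$
which is triangular. By (\ref{flow}), the charts of the first kind are of the second kind on the overlaps, with $(\tau,s)=(\pm t,\rho-r_i)$. So we have a complete flag of foliations, defined by $(t,f)$ near $r=2$. The hypersurfaces $r=\sigma_1$ and $r=\sigma_2$ are compact leaves of its first member.

It remains to compute the homotopy class. To any function $\rho:[2,3]\to[0,3]$ and any nonvanishing field $Z$ on the annulus, associate a flag of distributions $E(\rho,Z)$ on $S^1\times\{2\le r\le3\}$, as follows. Its first member is $TS^{p-1}\oplus\R Z$. The other members at $(t,v,r)$ are the kernels of $df$ at $(v,\rho(r))$, transported by the isomorphism which fixes $TS^{p-1}$ and sends $\partial_r$ to $Z$.

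Since the matrices $d\Phi_i^s$ are diagonal, (\ref{flow}) shows that our tangent flag is $E(\rho,Z)$ for $r\le\sigma_3$. On $S^1\times B_{\sigma_3}$ it is homotopic, by hypothesis and relative to the boundary, to the flag which is $E(\rho,Z)$ for $r\le3$ and is given by $(dt,\phi)$ on $S^1\times B_3$. Now $\rho$ is homotopic to the identity relative to the ends. Moreover $Z$ never points in the direction $-\partial_t$, so it is homotopic to $\partial_r$ through nonvanishing fields, relative to the boundary. As $E(\mathrm{id},\partial_r)$ is the flag of kernels of $(dt,\phi)$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of proposition \ref{fill}]
Since $B$ is a ball, $\phi=\phi_0$ is joined by a path of framings $\phi_s$ to the differential of an embedding $f_1:B\to\R^p$. On an open $p$-manifold, the differential is a weak homotopy equivalence from the space of immersions into $\R^p$ to the space of framings \cite{phil}. We apply this to the open collar, and deform the path $\phi_s$ with fixed ends. We obtain a path of pairs $(f_s,\phi_s)$ from $(f,\phi)$ to $(f_1,df_1)$. The latter pair is obviously fillable at $1$.

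Suppose that $(f_{s'},\phi_{s'})$ is fillable at $1$. By lemma \ref{return} it is fillable at $2$. Let $\chi(r)$ be a fixed function, equal to $0$ near $r=1$ and to $1$ near $r=2$. If $|s-s'|$ is less than some uniform constant, then
$$g=f_s+\chi(r)(f_{s'}-f_s)$$
is an immersion of $\{1\le r\le2\}$. Moreover, the framing of $B_1$ which equals $dg$ on this shell and $\phi_{s'}$ on $B_2$ is close to $\phi_s$, hence homotopic to it relative to $\partial B_1$. So the chart $(t,g)$ and the filling of $S^1\times B_2$ show that $(f_s,\phi_s)$ is fillable at $1$.

In finitely many steps we reach $s=0$. Outside $S^1\times B_1$, we extend the flag by the chart $(t,f)$.
\end{proof}

Theorem \ref{sub} is now established, and with it theorem \ref{main}.

\end{document}
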